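\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title{The classification of Gorenstein $h$-vectors of codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over any field, the $h$-vector of a graded Gorenstein algebra of codimension four is an SI-sequence. In particular it is unimodal. This extends Stanley's 1978 classification in codimension three to the only codimension in which the statement was undecided. The proof replaces restriction to a general line by the tensor product with a general Ulrich bundle on a space curve. We also show that level algebras of codimension three and type at most four are unimodal, and that there is a non-unimodal level algebra of codimension four and type two. This completes the list of pairs (codimension, type) that force unimodality.
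\end{abstract}

\maketitle

\section{Introduction}

Let $A=\bigoplus_{j=0}^eA_j$, with $A_e\neq0$, be a standard graded artinian algebra over a field $k$. Its \emph{$h$-vector} is $(h_0,\dots,h_e)$, where $h_j=\dim_kA_j$. Its \emph{codimension} is $h_1$ and its \emph{socle degree} is $e$. The algebra is \emph{level of type $h_e$} if its socle is $A_e$, and \emph{Gorenstein} if moreover $h_e=1$. The $h$-vector is \emph{unimodal} if it never strictly increases after a strict decrease. It is an \emph{SI-sequence} (after Stanley and Iarrobino) if it is symmetric and
\[
(h_0,\ h_1-h_0,\ \dots,\ h_{\lfloor e/2\rfloor}-h_{\lfloor e/2\rfloor-1})
\]
is an O-sequence, that is, the Hilbert function of a standard graded algebra. SI-sequences are unimodal.

\subsection*{What was known}
Over an infinite field every SI-sequence is a Gorenstein $h$-vector \cite{BL,Ha}. Stanley \cite{St1} proved the converse in codimension at most three and gave a non-unimodal example in codimension $13$. Bernstein and Iarrobino \cite{BI} gave non-unimodal examples in every codimension at least five.

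In codimension four, both unimodality and the SI property have remained open; see \cite{BI}, \cite[p.~66]{St2} and \cite{MNZ,MZ,Za2}. The SI property was proved for $h_2\le7$ by Iarrobino and Srinivasan \cite{IS}, and for $h_4\le33$, in characteristic zero, by Migliore, Nagel and Zanello \cite{MNZ}. The latter paper also proves unimodality when a value of the Hilbert function is sufficiently small. Seo and Srinivasan \cite{SS} proved unimodality for $h_4\le34$. The usual route to the SI property is the Weak Lefschetz Property, but that property can fail in codimension four \cite{Ik}.

For level algebras, Zanello \cite{Za1} found non-unimodal examples in codimension three. Boij and Zanello \cite{BZ} found monomial ones, and pointed out that the problem was open for small types. Weiss \cite{We}, following constructions proposed by Iarrobino, obtained non-unimodal examples of every type $\ge5$ in codimension three and of every type $\ge3$ in codimension four. His table \cite[Chapter 1]{We} leaves exactly five pairs (codimension, type) undecided:
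\[
(3,2),\quad(3,3),\quad(3,4),\quad(4,1),\quad(4,2).
\]
For the stronger property of log-concavity, Iarrobino \cite{Ia2} and Zanello \cite{Za2} decided every pair except $(3,2)$.

\subsection*{What is new}

\begin{main}\label{A}
Over any field, the $h$-vector of a standard graded artinian Gorenstein algebra of codimension at most four is an SI-sequence. In particular it is unimodal.
\end{main}

Thus, over any infinite field, the Gorenstein $h$-vectors with $h_1=4$ are exactly the SI-sequences with $h_1=4$. By artinian reduction, Theorem~\ref{A} applies to standard graded Gorenstein rings of codimension four and any dimension. In particular it proves the codimension four case of Stanley's conjecture that Gorenstein domains have unimodal $h$-vectors (see \cite[Conjecture 1.1]{MNZ}).

The other four pairs are easier, and we settle them too.

\begin{main}\label{B}
\begin{enumerate}
\item Over any field, every artinian level algebra of codimension three and type at most four has a unimodal $h$-vector.
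\item Over any field, every artinian level algebra of codimension three and type two has a log-concave $h$-vector.
\item Over any infinite field, there is an artinian level algebra of codimension four and type two whose $h$-vector is not unimodal.
\end{enumerate}
\end{main}

Together with \cite{We} and \cite{Za2}, these theorems give the following.

\begin{cor}
Let $k$ be algebraically closed of characteristic zero. All level $h$-vectors of codimension $r$ and type $t$ are unimodal if and only if $r\le2$, or $r=3$ and $t\le4$, or $(r,t)=(4,1)$. They are all log-concave if and only if $r\le2$, or $r=3$ and $t\le2$.
\end{cor}

Our results concern Hilbert functions. They do not decide the question, also raised in \cite{BZ}, of the Weak Lefschetz Property for Gorenstein algebras of codimension three.

\subsection*{The method}
Let $A=R/I$ be Gorenstein, where $R$ has four variables. The Koszul complex on two linear forms bounds the second difference of $h$ from above, in terms of the restriction of $A$ to a line. We allow the two linear forms to be commuting \emph{matrices} of linear forms. For a good choice of matrices, the resulting bound in degree $i$ is an integer $\rho_i$ determined by the Harder--Narasimhan filtration of the syzygy sheaf of $I_i$. If $\rho_i=0$, we obtain concavity of $h$. If $\rho_i>0$, the forms of $I$ of degree at most $i$ come from a sheaf of small rank and degree. We show that this forces $h_{i-1}-h_{i-2}$ to be as large as Macaulay's theorem requires.

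Reduction modulo two linear forms, and induction on the socle degree when $I_i$ has a common factor, come from \cite{MNZ}. Syzygy bundles were applied to Lefschetz problems in \cite{HMNW,BK}. Our matrices present Ulrich modules on curves, as in \cite{ES}.

\subsection*{Conventions}
Field extensions preserve Hilbert functions and socle dimensions. So, except in Section~\ref{example}, we assume that $k$ is algebraically closed. For a graded module $X$ put $H_X(j)=\dim_kX_j$. For a function $H$ on $\mathbf Z$ put $\Delta H(j)=H(j)-H(j-1)$. We write $x_+=\max(x,0)$, set $\binom xp=0$ for integers $x<p$, and put $P(j)=\binom{j+2}2$. Throughout, $R=k[x_1,x_2,x_3,x_4]$ and $\cO=\cO_{\PP^3}$.

\section{Growth of Hilbert functions}

We use Macaulay's theorem \cite[\S4.2]{BH}. A sequence of nonnegative integers $(g_i)$ with $g_0=1$ is an O-sequence if and only if $g_i\le g_{i-1}^{\langle i-1\rangle}$ for all $i\ge2$. Moreover, every homogeneous ideal has the Hilbert function of a lex-segment ideal. Macaulay's function $x\mapsto x^{\langle d\rangle}$ is strictly increasing and vanishes at $0$, so $x^{\langle d\rangle}-x$ is nonnegative and nondecreasing in $x$.

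\begin{lem}\label{growth}
\begin{enumerate}
\item Let $i\ge2$ and $1\le c\le i+1$. If $x\ge\binom{i+1}2-\binom{i+1-c}2$ is an integer, then $x^{\langle i-1\rangle}\ge x+c$.
\item If $T$ is a graded quotient of $k[x,y,z]$ and $\Delta H_T(j)\ge c\ge1$, then $H_T(j)\ge P(j)-P(j-c)$.
\item If $T$ is a graded quotient of $R$ and $j\ge0$, then $\Delta H_T(j)\le\frac{3}{j+3}H_T(j)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The coordinate ring of a plane curve of degree $c$ has dimension $x_0=\binom{i+1}2-\binom{i+1-c}2$ in degree $i-1$, and $x_0+c$ in degree $i$. So $x^{\langle i-1\rangle}-x\ge x_0^{\langle i-1\rangle}-x_0\ge c$.

(2) We may assume that $T$ is defined by a lex-segment ideal, with $x>y>z$. Since $H_{T/zT}(j)\ge\Delta H_T(j)\ge c$, the monomial $x^{c-1}y^{j-c+1}$ is nonzero in $T$. Hence so is every monomial of degree $j$ not divisible by $x^c$.

(3) We may assume that $T$ is defined by a monomial ideal. Consider the pairs $(u,x_p)$ in which $u$ is a monomial of degree $j-1$ and $x_pu\neq0$ in $T$. Weight such a pair by the exponent of $x_p$ in $x_pu$. Grouping the pairs by the product $x_pu$ shows that the total weight is $jH_T(j)$. Grouping them by $u$ shows that it is at most $(j+3)H_T(j-1)$. This is the stated inequality.
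\end{proof}

\section{Matrix lines}

Semistability means slope semistability. For a torsion-free sheaf $\cG$ of rank $r$ on $\PP^3$, let $\mu_1\ge\dots\ge\mu_r$ be the slopes of its Harder--Narasimhan factors, each repeated as many times as the rank of the factor. We call these \emph{the slopes of $\cG$}. They do not change when $\cG$ is modified in codimension two. Put
\[
\nu(\cG)=\sum_{p=1}^r(\mu_p+1)=c_1(\cG)+\rk\cG,\qquad
\lambda(\cG)=\sum_{p=1}^r(\mu_p+1)_+ .
\]
The function $\nu$ is additive on exact sequences.

We use three standard results, all valid in every characteristic.
\begin{itemize}
\item (Mehta--Ramanathan \cite{MR}, \cite[Theorem 7.2.1]{HL}.) The restriction of a semistable torsion-free sheaf on a smooth polarized projective variety of dimension at least two to a general hypersurface of sufficiently large degree is semistable.
\item (Faltings \cite{Fa}; see also \cite{Se}.) If $E$ is a semistable bundle on a smooth projective curve, there is a bundle $F\neq0$ with $H^0(E\otimes F)=H^1(E\otimes F)=0$.
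\item The stack of vector bundles of given rank and degree on a smooth connected projective curve is irreducible. So finitely many nonempty open conditions on such bundles can be met simultaneously.
\end{itemize}

A pair $L_1,L_2$ of commuting $m\times m$ matrices of linear forms has a Koszul complex
\begin{equation}\label{koszul}
0\longrightarrow R(-2)^m\xrightarrow{\binom{-L_2}{L_1}}R(-1)^{2m}\xrightarrow{(L_1\ L_2)}R^m .
\end{equation}

\begin{prop}\label{line}
Suppose we are given finitely many torsion-free sheaves on $\PP^3$ and finitely many nonzero forms in $R$. There are a smooth irreducible curve $C\subset\PP^3$, vector bundles $\cF,\cF'$ on $C$, and commuting $m\times m$ matrices $L_1,L_2$ of linear forms, with $m\ge1$, such that:
\begin{enumerate}
\item Each given sheaf is locally free along $C$, and no given form vanishes identically on $C$.
\item The complex \eqref{koszul} resolves $N=\bigoplus_jH^0(\cF(j))$. The Koszul complex of the transposed matrices resolves $N'=\bigoplus_jH^0(\cF'(j))$. In particular $N$ and $N'$ are generated in degree zero and have Hilbert function $m(j+1)_+$.
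\item For each given sheaf $\cG$ and each $s\in\mathbf Z$, both $h^0(\cG(s)\otimes\cF)$ and $h^0(\cG(s)\otimes\cF')$ are at most $m\lambda(\cG(s))$.
\end{enumerate}
\end{prop}

We call these data a \emph{matrix line adapted to} the given sheaves and forms.

\begin{proof}
Let $\cE$ range over $\cO$ and the Harder--Narasimhan factors of the given sheaves. Each $\cE$ is locally free outside codimension two. Applying the Mehta--Ramanathan theorem twice, we find a smooth irreducible complete intersection curve $C$ such that each $\cE$ is locally free along $C$, each $\cE|_C$ is semistable, and (1) holds. Let $\gamma$ be the genus of $C$. The operation $F\mapsto F'=F^\vee\otimes\omega_C$ is an involution on bundles of slope $\gamma-1$.

If $E$ is semistable on $C$ and $\deg E\le0$, then $H^0(E\otimes F)=0$ for some bundle $F$ of slope $\gamma-1$. Indeed, the bundle provided by Faltings' theorem has slope at least $\gamma-1$ by Riemann--Roch, and we can pass to a subsheaf of the same rank and the required degree.

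We claim that a single $F$ of slope $\gamma-1$ satisfies, for all $\cE$ and all $s\in\mathbf Z$,
\begin{equation}\label{natural}
\begin{aligned}
H^0(\cE(s)\otimes F)=H^0(\cE(s)\otimes F')=0&\quad\text{if }\mu(\cE)+s\le0,\\
H^1(\cE(s)\otimes F)=H^1(\cE(s)\otimes F')=0&\quad\text{if }\mu(\cE)+s\ge0.
\end{aligned}
\end{equation}
It suffices to treat the largest $s$ in the first line and the smallest $s$ in the second, so there are finitely many conditions. By Serre duality each has the form $H^0(E\otimes F)=0$ or $H^0(E\otimes F')=0$, with $E$ semistable of degree at most zero. Each condition is open, has a solution, and is preserved by direct sums. So they all have solutions of one common rank, and irreducibility proves the claim.

Put $\cF=F(1)$, $\cF'=F'(1)$ and $m=\rk F\cdot\deg C$. By \eqref{natural} and Riemann--Roch,
\[
h^0(\cE(s)\otimes\cF)=h^0(\cE(s)\otimes\cF')=m\cdot\rk\cE\cdot(\mu(\cE)+s+1)_+ .
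\]
The Harder--Narasimhan filtrations restrict to filtrations by subbundles on $C$. Summing over their factors gives (3).

For (2), choose coordinates such that $x_1,x_2$ have no common zero on $C$. They define a finite map $\pi:C\to\PP^1$. The bundle $\pi_*F$ has rank $m$, and it has no cohomology by \eqref{natural} for $\cE=\cO$. So $\pi_*F\cong\cO_{\PP^1}(-1)^m$. Hence $N$ is a free $k[x_1,x_2]$-module on $m$ generators of degree zero. The variables $x_3,x_4$ act on it by commuting matrices $X_3,X_4$ of linear forms in $x_1,x_2$. Put
\[
L_1=x_3\,\mathrm{Id}-X_3,\qquad L_2=x_4\,\mathrm{Id}-X_4 .
\]
Then $L_1$ is injective on $R^m$, with cokernel $k[x_1,x_2,x_4]^m$. On this cokernel $L_2$ is injective, with cokernel $N$. So \eqref{koszul} resolves $N$.

The same argument shows that the Koszul complex of the transposes resolves a module that is free over $k[x_1,x_2]$, and hence has depth two. That complex is a twist of the dual of \eqref{koszul}, so the module is $\Ext^2_R(N,R)(-2)$. Its associated sheaf is $\cF^\vee\otimes\omega_C(2)=\cF'$. Having depth two, the module equals $N'$.
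\end{proof}

Fix a matrix line. For a finitely generated graded $R$-module $X$ put
\[
\theta_p(X,j)=\tfrac1m\dim\Tor_p^R(X,N)_j,\qquad
\theta'_p(X,j)=\tfrac1m\dim\Tor_p^R(X,N')_j .
\]
Tensoring \eqref{koszul} with $X$ and taking the Euler characteristic in degree $j$ gives
\begin{equation}\label{euler}
\Delta^2H_X(j)=\theta_0(X,j)-\theta_1(X,j)+\theta_2(X,j).
\end{equation}
Let $A$ be an artinian Gorenstein quotient of $R$ of socle degree $e$, so that $A_j$ is dual to $A_{e-j}$. The kernel of the Koszul map $A_{j-2}^m\to A_{j-1}^{2m}$ is dual to the cokernel of the transposed map $A_{e+1-j}^{2m}\to A_{e+2-j}^m$. Hence
\begin{equation}\label{duality}
\theta_2(A,j)=\theta'_0(A,e+2-j).
\end{equation}

Matrix lines also bound spaces of sections in terms of slopes.

\begin{lem}\label{sections}
Let $\cG$ be a torsion-free sheaf on $\PP^3$.
\begin{enumerate}
\item If $\cG$ is reflexive, then $h^0(\cG)-h^0(\cG(-1))\le\sum_{s\ge0}\lambda(\cG(-s))$.
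\item In general, $h^0(\cG)\le\sum_{s\ge0}(s+1)\lambda(\cG(-s))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a matrix line adapted to $\cG$. There are exact sequences
\[
0\to\cG(-1)^m\xrightarrow{L_1}\cG^m\to\cG_1\to0,\qquad
0\to\cG_1(-1)\xrightarrow{L_2}\cG_1\to\cG\otimes\cF\to0,
\]
the first of which defines $\cG_1$. Here $L_1$ is injective because $\cG$ is torsion-free and $\det L_1\ne0$. The kernel of $L_2$ is $\mathcal Tor_1(\cG,\cF)$, which vanishes because $\cG$ is locally free along $C$.

A reflexive sheaf on $\PP^3$ has depth at least two at every closed point. So $H^0(\cG(-s))=H^1(\cG(-s))=0$ for $s\gg0$, and therefore $H^0(\cG_1(-s))=0$ for $s\gg0$. The two sequences now give
\[
m\bigl(h^0(\cG)-h^0(\cG(-1))\bigr)\le h^0(\cG_1)\le\sum_{s\ge0}h^0(\cG(-s)\otimes\cF)\le m\sum_{s\ge0}\lambda(\cG(-s)).
\]

(2) Apply (1) to $\cG^{\vee\vee}(-s)$ for all $s\ge0$, and add.
\end{proof}

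\section{The defect}\label{defect}

In Sections \ref{defect}--\ref{proofA}, $A=R/I$ is artinian Gorenstein of socle degree $e$. The ideal $I$ may contain linear forms. Put $h_j=H_A(j)$ and $g_j=h_j-h_{j-1}$.

Fix $i\ge1$ and let $V=I_i$. Let $\cM$ and $\cI$ be the kernel and the image of the evaluation map $V\otimes\cO\to\cO(i)$. Let $\cS\subset\cM$ be the step of the Harder--Narasimhan filtration for which all slopes of $\cS$ are $\ge-1$ and all slopes of $\cM/\cS$ are $<-1$. Define
\[
\cQ_0=(V\otimes\cO)/\cS,\qquad n=\nu(\cQ_0),\qquad \rho_i=i+1-n .
\]
We call the integer $\rho_i$ the \emph{defect} of $A$ in degree $i$. The exact sequence
\[
0\to\cM/\cS\to\cQ_0\to\cI\to0
\]
shows that $\cQ_0$ is torsion-free and that $n\le\nu(\cI)\le i+1$. Since $\cQ_0$ is globally generated, its slopes are nonnegative. Thus $0\le\rho_i\le i+1$. Note also that
\begin{equation}\label{lambdaM}
\lambda(\cM)=\nu(\cS)=\dim V-n .
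\end{equation}

\begin{lem}\label{restriction}
Take a matrix line adapted to $\cM$, to $\cI$ and, if $V\ne0$, to a nonzero form in $V$. Then $\theta_0(A,i)\le\rho_i$ and $\theta'_0(A,i)\le\rho_i$.
\end{lem}

\begin{proof}
Since $N$ is generated in degree zero, $(A\otimes N)_i$ is the cokernel of $V\otimes N_0\to N_i$, and $\dim N_i=m(i+1)$. So we must show that this map has rank at least $mn$. We may assume $V\neq0$.

The sequence $0\to\cM\otimes\cF\to V\otimes\cF\to\cI\otimes\cF\to0$ is exact, because $\cI$ is locally free along $C$. The map $\cI\otimes\cF\to\cF(i)$ of bundles on $C$ is generically an isomorphism, so it is injective. Hence the kernel of $V\otimes N_0\to N_i$ is $H^0(\cM\otimes\cF)$. By \eqref{lambdaM} it has dimension at most $m(\dim V-n)$, as required. The proof for $N'$ is the same.
\end{proof}

\begin{cor}\label{concave}
Let $i\ge1$. Suppose that $\rho_t=0$ for some $t$ with $1\le t\le e+2-i$. Then $g_i-g_{i-1}\le\rho_i$.
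\end{cor}

\begin{proof}
Take a matrix line to which Lemma~\ref{restriction} applies in both degrees $i$ and $t$. The module $A\otimes N'$ is generated in degree zero and vanishes in degree $t$. So it vanishes in degree $e+2-i$, and $\theta_2(A,i)=0$ by \eqref{duality}. Now \eqref{euler} gives $g_i-g_{i-1}\le\theta_0(A,i)\le\rho_i$.
\end{proof}

\section{A positive defect forces growth}

\begin{prop}\label{key}
Assume that every artinian Gorenstein quotient of $R$ of socle degree less than $e$ has a unimodal $h$-vector. If $1\le i\le e/2+2$ and $\rho_i>0$, then
\[
g_{i-1}\ \ge\ \binom{i+1}2-\binom{i+1-\rho_i}2\ >\ 0 .
\]
\end{prop}

\begin{proof}
Keep the notation of Section~\ref{defect}. The hypothesis $\rho_i>0$ says that $n\le i$, which gives the strict inequality. Since $g_{i-1}=\binom{i+1}2-\Delta H_I(i-1)$, we must prove
\begin{equation}\label{goal}
\Delta H_I(i-1)\le\binom n2 .
\end{equation}
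The left side is zero if $V=0$ or $i=1$. So assume that $V\ne0$ and $i\ge2$. Then $1\le n\le i$.

\medskip\noindent\emph{Step 1: lifting the ideal.}
Let $\cQ=\cQ_0^{\vee\vee}$, and let $r$ be its rank. The evaluation map induces $\varphi:\cQ\to\cO(i)$. The kernel of $\varphi$ is torsion-free and agrees with $\cM/\cS$ outside codimension two. So its slopes are $<-1$, and
\begin{equation}\label{nohom}
\operatorname{Hom}(\cO(s),\ker\varphi)=0\qquad\text{for }s\ge-1 .
\end{equation}
Let $\Gamma$ be the graded module with $\Gamma_j=H^0(\cQ(j-i))$. Then $\varphi$ gives a map $\Gamma\to R$ of degree zero. Put
\[
J=\varphi^{-1}(I)\subset\Gamma,\qquad \fa=\Gamma/J .
\]
We identify $\fa$ with an ideal of $A$. The image of $V$ in $\Gamma_i$ lies in $J_i$.

We claim that $J_j\to I_j$ is bijective for $j\le i$. It is injective by \eqref{nohom}. Let $f\in I_j$ and $s=i-j$. Multiplication by $f$ gives a map $R_s\otimes\cO\to V\otimes\cO\to\cQ$. It sends the kernel of $R_s\otimes\cO\to\cO(s)$ into $\ker\varphi$. That kernel is a quotient of a sum of copies of $\cO(-1)$, because the relations among the monomials of degree $s$ are generated by linear ones. By \eqref{nohom} it is sent to zero. We obtain a map $\cO(s)\to\cQ$, that is, an element of $\Gamma_j$, whose image in $R$ is $f$. This proves the claim.

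So it suffices to prove \eqref{goal} with $J$ in place of $I$.

\medskip\noindent\emph{Step 2: the slopes of $\cQ$.}
Write the slopes of $\cQ$ as $u_1-1\ge\dots\ge u_r-1$. Then $u_p\ge1$ and $\sum_pu_p=n$. If $u_1>n/2$, then the largest slope occurs only once, so it is an integer. Therefore
\[
a=\max\{u_1,\lceil n/2\rceil\},\qquad b=n-a
\]
are integers, with $a\ge b\ge0$ and $a\ge1$. Our goal becomes
\begin{equation}\label{goal2}
\Delta H_J(i-1)\le\binom a2+\binom b2+ab .
\end{equation}
For $s\ge0$ we have
\[
\lambda(\cQ(-s))=\sum_p(u_p-s)_+\le(a-s)_++(b-s)_+ .
\]
Indeed, the sum is at most $(a-s)_+$ if at most one $u_p$ exceeds $s$, and it is at most $n-2s$ otherwise. Lemma~\ref{sections}, applied to $\cQ(-1)$ and $\cQ(-2)$, gives
\begin{equation}\label{Gamma}
\Delta H_\Gamma(i-1)\le\binom a2+\binom b2,\qquad
H_\Gamma(i-2)\le\binom a3+\binom b3 .
\end{equation}

\medskip\noindent\emph{Step 3: the case $a^2\le(i+1)b$.}
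The algebra $T=A/(0:\fa)$ is dual to $\fa$, so $H_T(j)=H_\fa(e-j)$ for all $j$. Take $j=e+2-i$. Then $j\ge i-2\ge0$. By Lemma~\ref{growth}(3) and \eqref{Gamma},
\[
-\Delta H_\fa(i-1)=\Delta H_T(j)\le\frac{3H_\fa(i-2)}{j+3}
\le\frac3{i+1}\left(\binom a3+\binom b3\right)\le\frac{a^3}{i+1}\le ab .
\]
Since $H_J=H_\Gamma-H_\fa$, this and \eqref{Gamma} prove \eqref{goal2}.

\medskip
From now on assume that
\begin{equation}\label{case2}
a^2>(i+1)b .
\end{equation}
Put
\[
w=\lfloor b^2/a\rfloor+1,\qquad D=H_J(i-2+w)-H_J(i-2),
\]
so that $1\le w\le b+1$. We estimate $D$ from above and from below.

\medskip\noindent\emph{Step 4: an upper bound for $D$.}
We first check that $a=u_1>n/2$. This is clear if $n=1$. If $n\ge2$ and $a=\lceil n/2\rceil$, then $a\le2b$ and $2a\le n+1$. Hence $a^2\le2ab\le(i+1)b$, contrary to \eqref{case2}. So for $n\ge2$ we have $a=u_1>\lceil n/2\rceil$.

The first step of the Harder--Narasimhan filtration of $\cQ$ therefore has rank one. It is saturated in a reflexive sheaf, so it is reflexive, and hence is the line bundle $\cO(a-1)$. It defines an element $\sigma\in\Gamma_\alpha$, where
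\[
\alpha=i+1-a=\rho_i+b\ge b+1\ge w .
\]
The quotient $\overline\cQ=\cQ/\cO(a-1)$ is torsion-free, with slopes $u_2-1,\dots,u_r-1$. The space $(\Gamma/R\sigma)_j$ embeds in $H^0(\overline\cQ(j-i))$.

Let $f=\varphi(\sigma)\in R_\alpha$ and $A'=R/(I:f)$. This algebra is either zero or Gorenstein of socle degree $e-\alpha<e$. By hypothesis its Hilbert function is unimodal, and it is symmetric. So $H_{A'}(p)\le H_{A'}(q)$ whenever $p\le q$ and $p+q\le e-\alpha$. This applies to $p=i-2-\alpha=a-3$ and $q=p+w$, because
\[
p+q=2i-4-2\alpha+w\le e-\alpha .
\]
Put $J'=J\cap R\sigma=(I:f)\sigma$. Then $H_{J'}(j)=H_R(j-\alpha)-H_{A'}(j-\alpha)$, and so
\[
H_{J'}(i-2+w)-H_{J'}(i-2)\le\binom{a+w}3-\binom a3=w\binom a2+a\binom w2+\binom w3 .
\]

Next, $\lambda(\overline\cQ(t))=b+(r-1)t$ for $t\ge0$, and $\lambda(\overline\cQ(-s))\le(b-s)_+$ for $s\ge1$. By Lemma~\ref{sections}(2),
\begin{align*}
H_{J/J'}(i-2+w)&\le h^0(\overline\cQ(w-2))\\
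&\le\sum_{t=0}^{w-2}(w-1-t)\bigl(b+(r-1)t\bigr)+\sum_{s\ge1}(w-1+s)(b-s)_+\\
&=b\binom w2+(r-1)\binom w3+w\binom b2+\binom b3 .
\end{align*}
Adding the two estimates, and using $H_{J/J'}(i-2)\ge0$, we get
\begin{equation}\label{upper}
D\le w\binom a2+w\binom b2+\binom b3+n\binom w2+r\binom w3 .
\end{equation}

\medskip\noindent\emph{Step 5: a lower bound for $D$.}
Take a matrix line adapted to $\cS$, $\cQ_0$ and a nonzero form $v\in V$. Near $C$, the sheaf $\cQ$ equals $\cQ_0$ and is locally free. For $t\ge0$, the composite
\[
V\otimes N_t\longrightarrow(J\otimes_RN)_{i+t}\longrightarrow H^0(\cQ(t)\otimes\cF)
\]
therefore has kernel $H^0(\cS(t)\otimes\cF)$. All slopes of $\cS$ are $\ge-1$, so the dimension of this kernel is at most
\[
m\lambda(\cS(t))=m\nu(\cS(t))=m\bigl((t+1)\dim V-(n+rt)\bigr).
\]
The composite thus has rank at least $m(n+rt)$. Hence
\begin{equation}\label{tor0}
\theta_0(J,i+t)\ge n+rt\qquad(t\ge0).
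\end{equation}

Since $\cQ$ is locally free along $C$, the Koszul complex $0\to\cQ(-2)^m\to\cQ(-1)^{2m}\to\cQ^m$ is exact. Taking sections is left exact, so $\Tor_1(\Gamma,N)=0$. It follows that $\Tor_1(J,N)$ is a quotient of $\Tor_2(\fa,N)$. The latter embeds in $\Tor_2(A,N)$, because $N$ has projective dimension two. The form $v\in I_i$ is a nonzerodivisor on $N'$. So \eqref{duality} gives, for every $j$,
\begin{equation}\label{tor1}
\theta_1(J,j)\le\theta'_0(A,e+2-j)\le\tfrac1m\dim(N'/vN')_{e+2-j}\le i .
\end{equation}

By \eqref{euler}, \eqref{tor0} and \eqref{tor1}, we have $\Delta^2H_J(i+t)\ge n+rt-i$ for $t\ge0$. Therefore
\begin{equation}\label{lower}
\begin{aligned}
D&=w\,\Delta H_J(i-1)+\sum_{t=0}^{w-2}(w-1-t)\,\Delta^2H_J(i+t)\\
&\ge w\,\Delta H_J(i-1)+(n-i)\binom w2+r\binom w3 .
\end{aligned}
\end{equation}

\medskip\noindent\emph{Step 6: conclusion.}
Comparing \eqref{upper} with \eqref{lower} and dividing by $w$, we find
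\[
\Delta H_J(i-1)\le\binom a2+\binom b2+\frac1w\binom b3+\frac{i(w-1)}2 .
\]
Since $w>b^2/a$, the third term is at most $ab/6$. Since $w-1\le b^2/a$, and $ib<a^2$ by \eqref{case2}, the fourth term is at most $ab/2$. This proves \eqref{goal2}.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

We use induction on the socle degree $e$. The case $e=0$ is trivial. SI-sequences are unimodal, so the induction hypothesis allows us to use Proposition~\ref{key}. Put $c=\lfloor e/2\rfloor$ and $c'=e-c$.

We first show that
\begin{equation}\label{middle}
g_{c'}\ge0\qquad\text{and}\qquad g_{c+1}\le0 .
\end{equation}
If $e$ is odd, then $c'=c+1$, and $g_{c+1}=0$ by symmetry. If $e$ is even, then $c'=c$ and $g_{c+1}=-g_c$, so we need $g_c\ge0$. When $\rho_{c+1}>0$, this follows from Proposition~\ref{key}. When $\rho_{c+1}=0$, Corollary~\ref{concave} with $i=t=c+1$ gives $-2g_c\le0$. This proves \eqref{middle}.

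It follows that $\rho_{c+2}=0$. Otherwise Proposition~\ref{key} with $i=c+2$ would give $g_{c+1}>0$. So Corollary~\ref{concave} applies with $t=c+2$, and
\[
g_i-g_{i-1}\le\rho_i\qquad\text{for }1\le i\le c' .
\]
For each such $i$, one of the following therefore holds:
\begin{enumerate}
\item[(a)] $\rho_i=0$ and $g_i\le g_{i-1}$;
\item[(b)] $\rho_i>0$, \ $g_i\le g_{i-1}+\rho_i$, \ and \ $g_{i-1}\ge\binom{i+1}2-\binom{i+1-\rho_i}2>0$.
\end{enumerate}
In either case $g_i\ge0$ implies $g_{i-1}\ge0$. Starting from \eqref{middle}, we find that $g_0,\dots,g_{c'}$ are all nonnegative. For $2\le i\le c$ we then have $g_i\le g_{i-1}^{\langle i-1\rangle}$. This is immediate in case (a), and follows from Lemma~\ref{growth}(1) in case (b). By Macaulay's theorem $(g_0,\dots,g_c)$ is an O-sequence. \qed

\section{Level algebras of codimension three}

In three variables, two general linear forms define a general point, and no matrices are needed. Let $S=k[x,y,z]$, and let $A=S/I$ be level of socle degree $e$ and type $\tau$, with Hilbert function $h$. Let $\Omega$ be the dual module, graded by $\Omega_u=(A_{e-u})^*$, and put $\eta_u=H_\Omega(u)=h_{e-u}$. Since $A$ is level, $\Omega=S^\tau/Z$ for a graded submodule $Z$.

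For $u\ge0$, let $\kappa_u$ be the rank of $S^\tau/SZ_u$, where $SZ_u$ is the submodule generated by $Z_u$.

\begin{lem}\label{point}
Let $2\le j\le e$ and $u=e+2-j$. If $I_j\ne0$, then $\Delta^2h(j)=\Delta^2\eta(u)\le\kappa_u$.
\end{lem}

\begin{proof}
The equality follows from the definition of $\eta$. Let $l_1,l_2$ be linear forms defining a general point of $\PP^2$. As in \eqref{euler} and \eqref{duality}, their Koszul complex gives
\[
\Delta^2h(j)\le\dim\bigl(A/(l_1,l_2)A\bigr)_j+\dim\bigl(\Omega/(l_1,l_2)\Omega\bigr)_u .
\]
The first term is zero because $I_j\ne0$. The second is the codimension in $k^\tau$ of the space of values of $Z_u$ at a general point, which is $\kappa_u$.
\end{proof}

Suppose that $\kappa_u\ge1$. Let $B=S^\tau/\widetilde Z$ be the quotient of $S^\tau/SZ_u$ by its torsion submodule, and let $\Omega'$ be the image of $\widetilde Z$ in $\Omega$. For $v\le u$ we have $Z_v\subset\widetilde Z$. Hence
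\begin{equation}\label{split}
\eta_v=H_B(v)+H_{\Omega'}(v)\qquad(v\le u).
\end{equation}
The module $B$ is nonzero, torsion-free and generated in degree zero. So $B/zB$ has positive rank over $k[x,y]$, and one of its generators of degree zero spans a free submodule. Consequently
\begin{equation}\label{Bgrowth}
\Delta H_B(v)\ge v+1,\qquad H_B(v)\ge P(v)\qquad(v\ge0).
\end{equation}

\begin{proof}[Proof of Theorem \ref{B}(1)]
Suppose that $\tau\le4$ and that $h$ is not unimodal. Let $j$ be the first degree in which $h$ strictly increases after an earlier strict decrease. Then $2\le j\le e$, $I_j\ne0$ and $\Delta h(j-1)\le0<\Delta h(j)$. Put $u=e+2-j\ge2$. Lemma~\ref{point} gives $\kappa_u\ge1$, so $B$ and $\Omega'$ are defined.

The submodule $\Omega'$ is dual to a quotient $T$ of $A$, with $H_T(e-v)=H_{\Omega'}(v)$. By \eqref{split} and \eqref{Bgrowth},
\[
\Delta H_T(j)=\Delta h(j)+\Delta H_B(u-1)\ge u+1 .
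\]
Lemma~\ref{growth}(2) now gives
\[
h_j=H_T(j)+H_B(u-2)\ge P(j)-P(j-u-1)+P(u-2).
\]
Since $h_j\le P(j)$, we get $P(j-u-1)\ge P(u-2)>0$, and so $j\ge2u-1$. The function $P(j)-P(j-u-1)$ is nondecreasing in $j$. Hence $h_j\ge P(2u-1)=u(2u+1)$. On the other hand, $h_j=\eta_{u-2}\le\tau P(u-2)\le2u(u-1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(2)]
Let $\tau=2$, $2\le j\le e$ and $u=e+2-j$. We must show that $h_jh_{j-2}\le h_{j-1}^2$, or equivalently that $\eta_u\eta_{u-2}\le\eta_{u-1}^2$.

If $\Delta^2h(j)\le0$, this follows from the inequality of arithmetic and geometric means. If $I_j=0$, then $h=P$ in degrees up to $j$. If $\kappa_u=2$, then $\eta=2P$ in degrees up to $u$. In these two cases it follows from the log-concavity of $P$. By Lemma~\ref{point}, the only remaining case is $\Delta^2\eta(u)=\kappa_u=1$.

In this case $\widetilde Z$ is reflexive of rank one, so $\widetilde Z\cong S(-d)$ for some $d\ge0$. The socle of $\Omega$ is one-dimensional and lies in degree $e$. So its cyclic submodule $\Omega'$ is zero or isomorphic to $A'(-d)$, where $A'$ is a Gorenstein quotient of $S$ of socle degree $e-d$. Since $A'$ is unimodal, $H_{\Omega'}$ is nondecreasing up to degree $(e+d)/2$. Moreover
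\[
P(u)\le H_B(u)\le h_{e-u}\le P(e-u),
\]
so $u\le e/2$. Thus \eqref{split} and \eqref{Bgrowth} show that $s=\eta_{u-1}-\eta_{u-2}$ satisfies $s\ge u$. Hence $\eta_{u-1}\le2P(u-1)=u(u+1)\le s(s+1)$, and
\[
\eta_u\eta_{u-2}=(\eta_{u-1}+s+1)(\eta_{u-1}-s)=\eta_{u-1}^2+\eta_{u-1}-s(s+1)\le\eta_{u-1}^2 . \qedhere
\]
\end{proof}

\section{A non-unimodal level algebra of codimension four and type two}\label{example}

Let $k$ be infinite, and write $S=k[x,y,z]$ and $R=S[w]$. We write elements of the graded dual of $R$ in the dual monomial basis, using the letters $X,Y,Z,W$. The ring $R$ acts by contraction, denoted $\circ$. As in \cite{Za1,We}, we use the following observation of Iarrobino \cite{Ia1}.

\begin{lem}\label{general}
Let $0\le v\le d$, and let $U\subset(S_{d-v})^*$ be a subspace. A general $G\in(S_d)^*$ satisfies
\[
\dim(U+S_v\circ G)=\min\{P(d-v),\ \dim U+P(v)\}.
\]
\end{lem}

\begin{proof}
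By semicontinuity it suffices to find one such $G$. Take the sum of the evaluations at $P(v)$ general points of $k^3$. These points impose independent conditions on $S_v$. So $S_v\circ G$ is spanned by the evaluations at the same points in degree $d-v$. Evaluations span $(S_{d-v})^*$, so a general one lies outside any given proper subspace. The formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}(3)]
Choose a general $G\in(S_{68})^*$, and then a general $F_2\in(S_{69})^*$. Put
\[
M=W^{33}X^{32}Y^2Z^2,\qquad F_1=WG+M,\qquad A=R/\Ann(F_1,F_2).
\]
Then $A$ is level of type two and socle degree $69$. Let $v\in\{29,30,31\}$ and $j=69-v$. The number $h_j$ is the dimension of $R_v\circ F_1+R_v\circ F_2$. Project this space onto the span of the monomials divisible by $W^2$.

All monomials in $R_v\circ M$ are divisible by $W^2$, and no monomial in a contraction of $WG$ or of $F_2$ is. So the image of the projection is $R_v\circ M$. Put $\mathfrak q=(y^3,z^3)\subset S$. Then $\Ann(M)_v=(\mathfrak qR)_v$, so the image has dimension $\dim(R/\mathfrak qR)_v=9v-9$. The kernel of the projection is
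\[
(\mathfrak qR)_v\circ(WG)+S_v\circ F_2
=W(\mathfrak q_v\circ G)\ \oplus\ \bigl(\mathfrak q_{v-1}\circ G+S_v\circ F_2\bigr).
\]
By Lemma~\ref{general}, $G$ is annihilated by no nonzero form in $S$ of degree at most $34$. Also $\dim\mathfrak q_s=P(s)-9$ for $s\ge4$. So the first summand has dimension $P(v)-9$. By Lemma~\ref{general} again, the second has dimension
\[
\min\{P(j),\ P(v-1)-9+P(v)\}=\min\{P(j),\ (v+1)^2-9\}=P(j),
\]
since $P(j)\le861$ and $(v+1)^2-9\ge891$. Altogether $h_j=P(j)+P(v)+9v-18$. This gives
\[
(h_{38},h_{39},h_{40})=(1569,\ 1568,\ 1569).
\]
So $h$ is not unimodal. Since $h_{39}>P(39)$, the codimension of $A$ is four.
\end{proof}

\begin{thebibliography}{HMNW}

\bibitem[BI]{BI} D. Bernstein and A. Iarrobino, \emph{A nonunimodal graded Gorenstein Artin algebra in codimension five}, Comm. Algebra 20 (1992), 2323--2336.

\bibitem[BL]{BL} L. Billera and C. Lee, \emph{A proof of the sufficiency of McMullen's conditions for $f$-vectors of simplicial convex polytopes}, J. Combin. Theory Ser. A 31 (1981), 237--255.

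\bibitem[BZ]{BZ} M. Boij and F. Zanello, \emph{Level algebras with bad properties}, Proc. Amer. Math. Soc. 135 (2007); arXiv:math/0512198.

\bibitem[BK]{BK} H. Brenner and A. Kaid, \emph{Syzygy bundles on $\PP^2$ and the weak Lefschetz property}, Illinois J. Math. 51 (2007), 1299--1308.

\bibitem[BH]{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

\bibitem[ES]{ES} D. Eisenbud and F.-O. Schreyer, with an appendix by J. Weyman, \emph{Resultants and Chow forms via exterior syzygies}, J. Amer. Math. Soc. 16 (2003), 537--579.

\bibitem[Fa]{Fa} G. Faltings, \emph{Stable $G$-bundles and projective connections}, J. Algebraic Geom. 2 (1993), 507--568.

\bibitem[Ha]{Ha} T. Harima, \emph{Characterization of Hilbert functions of Gorenstein Artin algebras with the weak Stanley property}, Proc. Amer. Math. Soc. 123 (1995), 3631--3638.

\bibitem[HMNW]{HMNW} T. Harima, J. Migliore, U. Nagel and J. Watanabe, \emph{The weak and strong Lefschetz properties for Artinian $K$-algebras}, J. Algebra 262 (2003), 99--126.

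\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, second edition, Cambridge University Press, 2010.

\bibitem[Ia1]{Ia1} A. Iarrobino, \emph{Compressed algebras: Artin algebras having given socle degrees and maximal length}, Trans. Amer. Math. Soc. 285 (1984), 337--378.

\bibitem[Ia2]{Ia2} A. Iarrobino, \emph{Log-concave Gorenstein sequences}, J. Commut. Algebra 16 (2024), 25--36.

\bibitem[IS]{IS} A. Iarrobino and H. Srinivasan, \emph{Artinian Gorenstein algebras of embedding dimension four: components of $\PP\mathrm{Gor}(H)$ for $H=(1,4,7,\dots,1)$}, J. Pure Appl. Algebra 201 (2005), 62--96.

\bibitem[Ik]{Ik} H. Ikeda, \emph{Results on Dilworth and Rees numbers of Artinian local rings}, Japan. J. Math. 22 (1996), 147--158.

\bibitem[MR]{MR} V. B. Mehta and A. Ramanathan, \emph{Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982), 213--224.

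\bibitem[MNZ]{MNZ} J. Migliore, U. Nagel and F. Zanello, \emph{A characterization of Gorenstein Hilbert functions in codimension four with small initial degree}, Math. Res. Lett. 15 (2008), 331--349.

\bibitem[MZ]{MZ} J. Migliore and F. Zanello, \emph{Unimodal Gorenstein $h$-vectors without the Stanley--Iarrobino property}, Comm. Algebra 46 (2018).

\bibitem[SS]{SS} S. Seo and H. Srinivasan, \emph{On unimodality of Hilbert functions of Gorenstein Artin algebras of embedding dimension four}, Comm. Algebra 40 (2012); arXiv:1011.2732.

\bibitem[Se]{Se} C. S. Seshadri, \emph{Vector bundles on curves}, in: Linear algebraic groups and their representations, Contemp. Math. 153, Amer. Math. Soc., 1993, 163--200.

\bibitem[St1]{St1} R. Stanley, \emph{Hilbert functions of graded algebras}, Adv. Math. 28 (1978), 57--83.

\bibitem[St2]{St2} R. Stanley, \emph{Combinatorics and commutative algebra}, second edition, Birkh\"auser, 1996.

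\bibitem[We]{We} A. J. Weiss, \emph{Some new non-unimodal level algebras}, Ph.D. thesis, Tufts University, 2007; arXiv:0708.3354.

\bibitem[Za1]{Za1} F. Zanello, \emph{A non-unimodal codimension 3 level $h$-vector}, J. Algebra 305 (2006); arXiv:math/0505678.

\bibitem[Za2]{Za2} F. Zanello, \emph{Log-concavity of level Hilbert functions and pure $O$-sequences}, arXiv:2210.09447.

\end{thebibliography}

\end{document}
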